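# Noetherian enveloping algebras in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Lie algebra over a field of positive characteristic has a noetherian universal enveloping algebra if and only if it is finite-dimensional. This answers the 1974 question of Amayo and Stewart in every positive characteristic, with no further hypothesis on the Lie algebra or the field. We also determine all noetherian restricted enveloping algebras. The main step holds over every field: if $U(L)$ is noetherian, then all divided powers of the adjoint module are finitely generated.

## 1. Introduction

Amayo and Stewart asked whether an infinite-dimensional Lie algebra $L$ can have a noetherian enveloping algebra $U(L)$ [AS, Question 27]. Sierra and Walton conjectured that it cannot [SW]. For the Hopf algebras considered here, the antipode shows that left and right noetherianity are equivalent.

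### Previous results

In characteristic zero the conjecture is known for:

- the Witt and Virasoro algebras (Sierra–Walton [SW]);
- Krichever–Novikov algebras and their subalgebras (Buzaglo [Bu], Buzaglo–Ingalls [BI]);
- derivation algebras of finitely generated associative algebras (Bell–Buzaglo [BB]);
- simple, and more generally perfect, $\mathbb Z^n$-graded Lie algebras with finite-dimensional components (Andruskiewitsch–Mathieu [AM], Mathieu [Ma]).

In positive characteristic the best previous results are those of Summerfield and Topley [ST], who work over a perfect field. They prove the statement for restricted Lie algebras. They also prove it for graded Lie algebras that have a finite-dimensional degree-zero part and contain an $\mathbb N$-graded subalgebra of nonzero polylogarithmic growth. Their method constructs a large central subalgebra of $U(L)$.

### New results

**Theorem A.** *Let $L$ be a Lie algebra over a field of characteristic $p>0$. Then $U(L)$ is noetherian if and only if $L$ is finite-dimensional.*

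The method also applies to restricted enveloping algebras. The next theorem is the analogue, for restricted Lie algebras, of the conjecture that only polycyclic-by-finite groups have noetherian group algebras.

**Theorem B.** *For a restricted Lie algebra $\mathfrak g$ over a field of characteristic $p>0$, the following are equivalent.*

1. *The restricted enveloping algebra $u(\mathfrak g)$ is noetherian.*
2. *$\mathfrak g$ is generated, as a restricted Lie algebra, by a finite-dimensional Lie subalgebra.*
3. *$u(\mathfrak g)$ is a finite module over a finitely generated central subalgebra.*

Both theorems come from a finiteness result valid in all characteristics. Write $\Gamma^nL=(L^{\otimes n})^{S_n}$ for the $n$-th divided power of the adjoint module. In characteristic zero it is isomorphic to the symmetric power $S^nL$.

**Theorem C.** *Let $L$ be a Lie algebra over any field. If $U(L)$ is noetherian, then $\Gamma^nL$ is a finitely generated $U(L)$-module for every $n\ge0$.*

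The conjecture in characteristic zero is not settled here. In that case Theorem C gives a new necessary condition, and Corollary 7.1 proves the conjecture for integral forms. Corollary 7.2 is an application to pro-$p$ groups.

Theorem C implies Theorem A because $p$-th powers of linear forms are invariant polynomials.

**Lemma 1.1.** *In characteristic $p$, if $\Gamma^pL$ is a finitely generated $U(L)$-module, then $L$ is finite-dimensional.*

*Proof.* Let $\xi\in L^*$, $z\in L$ and $\gamma\in\Gamma^pL$. Since $\gamma$ is symmetric, $\xi^{\otimes p}(z\gamma)$ is a sum of $p$ equal terms, so it vanishes. Hence $\xi^{\otimes p}$ is a linear form on $H_0(L,\Gamma^pL)=\Gamma^pL/L\,\Gamma^pL$.

Let $\xi$ run over the coordinate functionals of a basis $(e_i)$ of $L$. This shows that the classes of the $e_i^{\otimes p}$ are linearly independent in $H_0(L,\Gamma^pL)$. That space is finite-dimensional when $\Gamma^pL$ is finitely generated. ∎

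### Method

We prove Theorem C by induction on $n$. The acyclicity of the Weil complex bounds $H_0(L,\Gamma^nL)$ by the homology of lower divided powers (§4). This is the classical transgression argument of Weil, Cartan and Koszul [Ca, Ko], written with divided powers.

For positively graded $L$, Nakayama's lemma would then finish the induction. In general there is no Nakayama lemma, and the main new ingredient is a substitute for it. We approximate $\Gamma^nL$ by a bimodule in which only the relation $x\cdot x^{\otimes n}=0$ and its polarizations are imposed. We then show that noetherianity alone makes the Koszul cohomology of these bimodules finitely generated (§3). The two ingredients are combined in §5.

Throughout, $k$ is a field and unmarked tensor products are over $k$. Sections 2–5 make no assumption on its characteristic.

## 2. Divided powers and the Koszul complex

Let $V$ be a vector space with basis $(e_i)$. Under the shuffle product, $\Gamma V=\bigoplus_n\Gamma^nV$ is the divided power algebra. It has a basis $e^{[\alpha]}$ indexed by finitely supported multi-indices. Here $e^{[\alpha]}$ is the sum of the distinct words containing each $e_i$ exactly $\alpha_i$ times.

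Let $\partial_i$ be the operator that lowers $\alpha_i$ by one, and kills $e^{[\alpha]}$ if $\alpha_i=0$. The $\partial_i$ are commuting derivations of $\Gamma V$, and each element is killed by all but finitely many of them. The natural inclusion $\Gamma^nV\subseteq V\otimes\Gamma^{n-1}V$ is
$$\gamma\longmapsto\sum_i e_i\otimes\partial_i\gamma. \tag{2.1}$$
In particular, (2.1) is independent of the basis and natural in $V$. It is a module map when $V$ is a module over a Lie algebra.

Put
$$E(V)=\Lambda V\otimes\Gamma V,\qquad E_n(V)=\bigoplus_{q=0}^n\Lambda^qV\otimes\Gamma^{n-q}V .$$
We call $n$ the *weight* and $q$ the *cohomological degree*. Write $\varepsilon_v$ for left exterior multiplication by $v$, and $\varepsilon_i=\varepsilon_{e_i}$. The Koszul differential
$$\kappa=\sum_i\varepsilon_i\partial_i$$
preserves weight and makes $E(V)$ a differential graded algebra. We have $E(V\oplus W)=E(V)\otimes E(W)$ as complexes.

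**Lemma 2.1.** *The complex $(E_n(V),\kappa)$ is acyclic for $n\geq1$.*

*Proof.* For $V=ke$ the complex is the isomorphism $ke^{[n]}\to k\,(e\otimes e^{[n-1]})$. The Künneth formula gives the finite-dimensional case. The general case follows by taking a direct limit. ∎

## 3. A finiteness theorem for noetherian algebras

This section uses no Lie structure. Let $A$ be a $k$-algebra and $L$ a vector space with a linear map $L\to A$. For $a\in A$ and $x\in L$, write $ax$ for the product of $a$ with the image of $x$.

For a subspace $V\subseteq L$ put
$$X(V)=A\otimes E(V),\qquad X_n(V)=A\otimes E_n(V).$$
These are complexes of left $A$-modules under $\kappa$. Using a basis $(e_i)$ of $V$, define
$$\tau:X_{n+1}(V)\to X_n(V),\qquad \tau(a\otimes y)=\sum_i ae_i\otimes\partial_i y,$$
where $\partial_i$ acts on the factor $\Gamma V$. The map $\tau$ is $A$-linear, preserves cohomological degree, and commutes with $\kappa$. By (2.1), it is independent of the basis and compatible with the inclusions $X(V)\subseteq X(L)$.

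**Proposition 3.1.** *If $A$ is left noetherian, then for each $n\geq 0$ the complex*
$$C_n=X_n(L)/\tau X_{n+1}(L)$$
*has finitely generated cohomology modules over $A$.*

*Proof.* We shall find one finite-dimensional subspace of $L$ on which every cohomology class can be represented.

**Step 1: a filtration.** For a subspace $V\subseteq L$, let $F_s^V\subseteq X(L)$ be the span of the products $y\mu$ with $y\in X(V)$ and $\mu\in E_t(L)$, $t\le s$. Then
$$F_0^V=X(V),\qquad X_n(L)\subseteq F_n^{\{0\}},\qquad F_s^V\subseteq F_s^{V'}\ \text{ for }V\subseteq V'.$$

If $L=V\oplus W$, then $F_s^V=\bigoplus_{t\le s}X(V)\otimes E_t(W)$. Take a basis of $L$ that is the union of bases of $V$ and $W$. The differential $\kappa$ preserves $t$. The terms of $\tau$ indexed by the basis of $V$ preserve $t$, and the other terms lower $t$.

Hence $\kappa$ and $\tau$ preserve $F_s^V$, and there is an isomorphism of complexes
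$$F_s^V/F_{s-1}^V\;\cong\;X(V)\otimes E_s(L/V),\qquad y\mu\mapsto y\otimes\bar\mu\quad (y\in X(V),\ \mu\in E_s(L)). \tag{3.1}$$
Under this isomorphism $\tau$ becomes $\tau\otimes1$.

**Step 2: lowering the filtration.** We prove the following claim.

> Let $1\le s\le n$ and let $V\subseteq L$ be finite-dimensional. There is a finite-dimensional $V'\supseteq V$ such that every cohomology class of $C_n$ represented by an element of $F_s^V$ is represented by an element of $F_{s-1}^{V'}$.

The $A$-module $X_{n-s}(V)$ is finitely generated. Since $A$ is left noetherian, so is its submodule $X_{n-s}(V)\cap\tau X(L)$. Choose preimages under $\tau$ of finitely many generators. They lie in $X(V')$ for some finite-dimensional $V'\supseteq V$, and then
$$X_{n-s}(V)\cap\tau X(L)\subseteq\tau X(V'). \tag{3.2}$$

Let $c\in F_s^V\cap X_n(L)$ be homogeneous in cohomological degree, with $\kappa c\in\tau X(L)$. Choose a complement $W$ of $V$, with ordered basis $(w_j)$. Write
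$$\kappa c\equiv\sum_\mu y_\mu\,\mu\pmod{F_{s-1}^V},\qquad y_\mu\in X_{n-s}(V),$$
where $\mu$ runs over the monomial basis of $E_s(W)$.

For $\mu=w_{j_1}\wedge\dots\wedge w_{j_r}\otimes w^{[\alpha]}$, put
$$\delta_\mu=\iota_{j_r}\cdots\iota_{j_1}\partial^\alpha .$$
Here $\iota_j$ is contraction on $\Lambda L$ by the coordinate functional of $w_j$, extended by zero on $V$. For homogeneous $y\in X(V)$ we have $\delta_\mu(y\mu)=\pm y$. We also have $\delta_\mu(y\nu)=0$ for every other monomial $\nu\in E(W)$ of weight at most $s$. Since $\delta_\mu$ commutes with $\tau$,
$$y_\mu=\pm\,\delta_\mu(\kappa c)\in\tau X(L).$$
By (3.2), every $y_\mu$ lies in $\tau X(V')$.

Now apply (3.1) to $V'$, and let $\bar c$ be the image of $c$ in $X(V')\otimes E_s(L/V')$. Since $F^V_{s-1}\subseteq F^{V'}_{s-1}$,
$$\kappa\bar c=\sum_\mu y_\mu\otimes\bar\mu\ \in\ \tau X(V')\otimes E_s(L/V').$$
Thus $\bar c$ defines a cocycle in
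$$\bigl(X(V')/\tau X(V')\bigr)\otimes E_s(L/V').$$
As $s\ge1$, this complex is acyclic by Lemma 2.1 and the Künneth formula. So there are $u,v\in F_s^{V'}$, of weights $n$ and $n+1$ respectively, such that
$$c-\kappa u-\tau v\in F_{s-1}^{V'}.$$
This element represents the same class as $c$, which proves the claim.

**Step 3: conclusion.** Start with $V=\{0\}$ and $s=n$, and apply the claim $n$ times. We obtain a finite-dimensional subspace $V''$ such that every cohomology class of $C_n$ is represented in $X_n(V'')$. So $H^*(C_n)$ is a subquotient of the finitely generated $A$-module $X_n(V'')$, and is finitely generated. ∎

## 4. The Weil complex

From now on $L$ is a Lie algebra with basis $(e_i)$, and $U=U(L)$. For a left module $M$ we write $H_q(L,M)=\operatorname{Tor}_q^U(k,M)$. The spaces $\Lambda L$ and $\Gamma L$ carry the adjoint action.

We shall use the identity
$$\sum_i e_i\cdot\partial_i\gamma=0\qquad(\gamma\in\Gamma^nL). \tag{4.1}$$
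By (2.1), its left side is the sum over $2\le j\le n$ of the tensors obtained from $\gamma$ by bracketing the first factor into the $j$-th. The tensor $\gamma$ is symmetric in these two factors. Symmetric $2$-tensors are spanned by the elements $x\otimes x$ and $x\otimes y+y\otimes x$, and the bracket kills both. This proves (4.1).

**Proposition 4.1.** *For every $n\ge1$,*
$$\dim H_0(L,\Gamma^nL)\le\sum_{m=0}^{n-1}\dim H_{2(n-m)-1}(L,\Gamma^mL).$$

*Proof.* Let $b$ be the Chevalley–Eilenberg boundary on $E(L)=\Lambda L\otimes\Gamma L$:
$$\begin{aligned}b(x_1\wedge\dots\wedge x_q\otimes\gamma)={}&\sum_r(-1)^r\,x_1\wedge\dots\widehat{x_r}\dots\wedge x_q\otimes x_r\gamma\\&+\sum_{r<t}(-1)^{r+t}\,[x_r,x_t]\wedge x_1\wedge\dots\widehat{x_r}\dots\widehat{x_t}\dots\wedge x_q\otimes\gamma .\end{aligned}$$
The complex $(\Lambda L\otimes\Gamma^mL,b)$ computes $H_*(L,\Gamma^mL)$; see [We, Chapter 7].

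We first check that $h=b\kappa+\kappa b$ is zero. Let $\theta_z$ denote the diagonal action of $z\in L$ on $E(L)$. We have
$$b\varepsilon_z+\varepsilon_zb=-\theta_z,\qquad \kappa\varepsilon_z+\varepsilon_z\kappa=0,\qquad \kappa\theta_z=\theta_z\kappa.$$
The first identity is Cartan's formula, and the last holds because (2.1) is a module map. Together they give $h\varepsilon_z=\varepsilon_zh$. On $\Lambda^0L\otimes\Gamma L$ we have $h\gamma=-\sum_ie_i\cdot\partial_i\gamma=0$ by (4.1). Hence $h=0$.

Give $\Lambda^qL\otimes\Gamma^mL$ the homological degree $q+2m$. Both $b$ and $\kappa$ lower this degree by one, so $\mathcal W=(E(L),b+\kappa)$ is a chain complex. Since $b$ lowers weight, the increasing filtration of $\mathcal W$ by weight has quotients $(E_j(L),\kappa)$. By Lemma 2.1, $H_d(\mathcal W)=0$ for $d>0$.

The terms with $m<n$ form a subcomplex $\mathcal W'$. The quotient $\mathcal W/\mathcal W'$ vanishes below degree $2n$. It equals $\Gamma^nL$ in degree $2n$ and $L\otimes\Gamma^nL$ in degree $2n+1$. The long exact sequence therefore gives an injection
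$$H_0(L,\Gamma^nL)=H_{2n}(\mathcal W/\mathcal W')\hookrightarrow H_{2n-1}(\mathcal W').$$
Finally, filter $\mathcal W'$ by $m$. The quotients are the complexes $(\Lambda L\otimes\Gamma^mL,b)$ shifted by $2m$, for $0\le m<n$. This gives the stated bound. ∎

In characteristic $2$ this already proves Theorem A. Combined with the proof of Lemma 1.1, it gives
$$\dim L\le\dim H_3(L,k)+\dim H_1(L,L),$$
and the right side is finite when $U$ is noetherian. For larger $p$ we must control the intermediate divided powers.

## 5. Finite generation of divided powers

We prove Theorem C in a slightly more general form, which is needed for Theorem B.

**Theorem 5.1.** *Let $A=U/J$ be a left noetherian quotient algebra of $U=U(L)$. Assume:*

- **(H1)** *$J$ annihilates $\Gamma^nL$ for every $n\geq0$;*
- **(H2)** *every finitely generated left $A$-module has a resolution by finitely generated free $U$-modules.*

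*Then $\Gamma^nL$ is a finitely generated $A$-module for every $n\ge0$.*

If $U$ is noetherian, both hypotheses hold for $A=U$. The resolutions in (H2) may have infinite length. We keep the hypotheses of Theorem 5.1 throughout this section.

### 5.1. Bimodules of finite type

A *bimodule* means an $(A,U)$-bimodule. If $T$ is a bimodule and $M$ is a left $U$-module, then $T\otimes M$ is a bimodule by
$$a(t\otimes m)=at\otimes m,\qquad (t\otimes m)z=tz\otimes m-t\otimes zm\qquad(a\in A,\ z\in L). \tag{5.1}$$
We use this rule regardless of the order in which the tensor factors are written.

Fix a free resolution $P$ of the trivial left $U$-module $k$. For a bounded complex $B$ of bimodules, define left $A$-modules
$$h_i(B)=H_i(B\otimes_UP)\qquad(i\in\mathbb Z),$$
where cohomological degree $q$ in $B$ counts as homological degree $-q$. These hyper-Tor modules are invariant under quasi-isomorphism. Short exact sequences of complexes give long exact sequences for them. For a single bimodule $B$ in degree $0$, we have $h_0(B)=B/BL$.

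Say that $B$ has *finite type* if every $h_i(B)$ is a finitely generated $A$-module. Since $A$ is left noetherian, this property is closed under extensions of complexes. By truncation, a bounded complex has finite type whenever all its cohomology bimodules do.

**Lemma 5.2.** *Let $T$ be a bimodule that is finitely generated as a left $A$-module. Let $M$ be a finitely generated left $A$-module. Then $T\otimes M$ has finite type.*

*Proof.* By (5.1),
$$(T\otimes M)\otimes_UP\cong T\otimes_U(M\otimes P),$$
where $L$ acts diagonally on $M\otimes P$. The tensor product of any $U$-module with a free $U$-module is free. So $M\otimes P$ is a free resolution of $M$, and
$$h_i(T\otimes M)\cong\operatorname{Tor}_i^U(T,M)$$
as left $A$-modules. Compute the right side using a resolution given by (H2). It is then a subquotient of a finite direct sum of copies of $T$. ∎

### 5.2. The bimodules $K_n$

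Multiplication $A\otimes L\to A$ is a bimodule map for (5.1), because $azx-a[z,x]=axz$. Since (2.1) is a module map, the operators $\tau$ and $\kappa$ on $X(L)$ are also bimodule maps. Define bimodules
$$K_n=\operatorname{coker}\bigl(\tau:A\otimes\Gamma^{n+1}L\to A\otimes\Gamma^nL\bigr).$$
By (H1) with $n=0$, we have $K_0=A/AL=k$. The complex of Proposition 3.1 is the complex of bimodules
$$C_n:\qquad K_n\to L\otimes K_{n-1}\to\dots\to\Lambda^nL\otimes K_0 .$$

By (H1) there is a surjection $A\otimes\Gamma^nL\to\Gamma^nL$, given by $a\otimes\gamma\mapsto a\gamma$. It kills the image of $\tau$ by (4.1). It kills $(A\otimes\Gamma^nL)L$ by (5.1). We obtain a surjection of left $A$-modules
$$h_0(K_n)\twoheadrightarrow\Gamma^nL. \tag{5.2}$$

We next resolve $K_n$ in terms of the complexes $C_j$. Put
$$D_n=\bigoplus_{q+j+m=n}\Lambda^qL\otimes K_j\otimes\Gamma^mL,$$
with cohomological degree $q$.

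Since $\partial_i$ commutes with $\tau$, it induces an operator $\partial_i':K_j\to K_{j-1}$. Write $\partial_i''$ for $\partial_i$ acting on the last factor $\Gamma L$. Set
$$d=\sum_i\varepsilon_i(\partial_i''-\partial_i').$$
The operators $\partial_i''-\partial_i'$ commute with one another, so $d^2=0$. By (2.1), both $\sum_i\varepsilon_i\partial_i'$ and $\sum_i\varepsilon_i\partial_i''$ are bimodule maps. Thus $D_n$ is a bounded complex of bimodules.

**Lemma 5.3.** *We have $H^q(D_n)=0$ for $q>0$, and $H^0(D_n)\cong K_n$ as bimodules.*

*Proof.* Define a linear operator on $\bigl(\bigoplus_jK_j\bigr)\otimes\Gamma L$ by
$$\Phi(x\otimes\gamma)=\sum_\alpha(\partial')^\alpha x\otimes e^{[\alpha]}\gamma .$$
The sum is finite on each element. The operator $\Phi$ preserves $j+m$, and $\Phi-1$ strictly lowers $j$. So $\Phi$ is invertible.

The operator $\Phi$ commutes with each $\partial_i'$. The Leibniz rule gives $\partial_i''\Phi=\Phi(\partial_i''+\partial_i')$. Therefore
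$$(\partial_i''-\partial_i')\Phi=\Phi\,\partial_i''.$$
Hence $1\otimes\Phi$ gives an isomorphism of complexes of vector spaces
$$\bigoplus_{j=0}^nK_j\otimes\bigl(E_{n-j}(L),\kappa\bigr)\;\cong\;D_n .$$
By Lemma 2.1, the only nonzero cohomology of $D_n$ is $H^0(D_n)=\Phi(K_n\otimes1)$.

The projection of $D_n^0$ onto its summand $K_n\otimes\Gamma^0L=K_n$ is a bimodule map. It sends $\Phi(x\otimes1)$ to $x$, so it restricts to a bimodule isomorphism $H^0(D_n)\to K_n$. ∎

### 5.3. Proof of Theorem 5.1

We use induction on $n$, starting from $\Gamma^0L=k$. Let $n\ge1$, and suppose that $\Gamma^mL$ is finitely generated for all $m<n$.

By (H2), $H_q(L,\Gamma^mL)$ is finite-dimensional for all $q$ and all $m<n$. Proposition 4.1 then gives
$$\dim H_0(L,\Gamma^nL)<\infty. \tag{5.3}$$

The differential $d$ does not increase $m$, so $D_n$ is filtered by the subcomplexes $m\le m_0$. Up to the sign of the differential, the successive quotients are
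$$C_{n-m}\otimes\Gamma^mL\qquad(0\le m\le n).$$
Their cohomology bimodules are $H^q(C_{n-m})\otimes\Gamma^mL$. For $m<n$ these have finite type, by Proposition 3.1, the induction hypothesis and Lemma 5.2. Hence the subcomplex $D_n'$ consisting of the terms with $m<n$ has finite type.

The quotient $D_n/D_n'$ is $K_0\otimes\Gamma^nL=k\otimes\Gamma^nL$, in degree $0$. By Lemma 5.3, the long exact sequence contains an exact sequence of left $A$-modules
$$h_0(D_n')\longrightarrow h_0(K_n)\longrightarrow H_0(L,\Gamma^nL).$$
The first term is finitely generated, and the last is finite-dimensional by (5.3). So $h_0(K_n)$ is finitely generated. By (5.2), so is $\Gamma^nL$. ∎

**Proof of Theorems C and A.** Theorem C is the case $A=U$ of Theorem 5.1. In characteristic $p$, Theorem C and Lemma 1.1 show that $L$ is finite-dimensional if $U(L)$ is noetherian. The converse follows from the Poincaré–Birkhoff–Witt (PBW) theorem and the Hilbert basis theorem. ∎

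## 6. Restricted enveloping algebras

We now prove Theorem B. We use the restricted PBW theorem [Ja, Chapter V]: the ordered monomials in a basis of $\mathfrak g$, with all exponents less than $p$, form a basis of $u(\mathfrak g)$.

**(2) implies (3).** In this case $u(\mathfrak g)$ is a quotient of $U(L)$ with $\dim L<\infty$, and we use Jacobson's classical argument. For each basis element $e_i$ of $L$, the operators $(\operatorname{ad}e_i)^{p^j}$, $j\geq 0$, are linearly dependent. So some nonzero linear combination of the $e_i^{p^j}$ is central in $U(L)$. By PBW, $U(L)$ is a finite module over the subalgebra generated by these finitely many central elements. This property passes to quotients.

**(3) implies (1).** This follows from the Hilbert basis theorem.

**(1) implies (2).** Put $A=u(\mathfrak g)$. The left ideal $A\mathfrak g$ is generated by a finite subset of $\mathfrak g$. Let $\mathfrak h$ be the restricted subalgebra generated by that subset. Restricted PBW gives $\mathfrak h=A\mathfrak h\cap\mathfrak g=\mathfrak g$. So $\mathfrak g$ is finitely generated as a restricted Lie algebra.

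Take any finite generating set of $\mathfrak g$, and let $L$ be the ordinary Lie subalgebra it generates. We show that $\dim L<\infty$. The natural map $U=U(L)\to A$ is surjective; call its kernel $J$. By Theorem 5.1 and Lemma 1.1, it suffices to verify (H1) and (H2).

*Verification of (H1).* The normalizer of $L$ in $\mathfrak g$ is a restricted subalgebra containing $L$, so it equals $\mathfrak g$. Thus $L$ is a restricted $\mathfrak g$-module. So are $L^{\otimes n}$ and its submodule $\Gamma^nL$.

*Verification of (H2).* We show that $A$ is the quotient of $U$ by a finite central regular sequence.

Let $\mathfrak p\subseteq U$ be the span of the elements $e_i^{p^j}$, $j\ge0$. Since $\operatorname{ad}(x^p)=(\operatorname{ad}x)^p$, we have $[\mathfrak p,\mathfrak p]\subseteq L$. Jacobson's formula for $(x+y)^p$ then shows that $\mathfrak p$ is a restricted subalgebra of $U$. Comparing the two PBW bases gives $U=u(\mathfrak p)$.

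The map $U\to A$ restricts to a surjection $\mathfrak p\to\mathfrak g$ of restricted Lie algebras. Let $Z$ be its kernel. Then $[Z,\mathfrak p]\subseteq Z\cap L=0$. So $Z$ is central in $U$, and $J=ZU$.

Let $Z_j$ be the space of elements of $Z$ of PBW degree at most $p^j$, and put $Z_{-1}=0$. An element of $Z_j\setminus Z_{j-1}$ has a leading term of the form $\sum_i\lambda_ie_i^{p^j}$. Its $p$-th power has leading term $\sum_i\lambda_i^pe_i^{p^{j+1}}$. Raising all entries of a matrix to the $p$-th power preserves its rank. Therefore the $p$-th power map sends linearly independent subsets of $Z_j/Z_{j-1}$ to linearly independent subsets of $Z_{j+1}/Z_j$.

Choose bases of these quotients successively, at each stage extending the $p$-th powers of the preceding basis. Lifting the newly chosen elements gives a set $S\subseteq Z$ such that
$$\{z^{p^j}:z\in S,\ j\ge0\}$$
is a basis of $Z$. By restricted PBW, the central subalgebra $R=u(Z)$ is the polynomial ring $k[S]$, and $U$ is a free $R$-module.

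We claim that $S$ is finite. Write $U_+$ and $R_+$ for the augmentation ideals. Since $L$ is finitely generated, $U_+/JU_+$ is a finitely generated left $A$-module. Hence its submodule $J/JU_+$ is finitely generated. As $Z$ is central, $U_+J=JU_+$. So $L$ acts trivially on $J/JU_+$, which is therefore finite-dimensional.

On the other hand, freeness gives $J\cong R_+\otimes_RU$, and so
$$J/JU_+\cong R_+\otimes_Rk=R_+/R_+^2 .$$
This space has basis $S$, which proves the claim.

The Koszul complex on $S$ now resolves $A=U\otimes_Rk$ by finitely generated free $U$-modules. Every finitely generated $A$-module $M$ fits into an exact sequence
$$0\to M'\to A^r\to M\to0$$
with $M'$ finitely generated over $A$. If $M'$ is of type $FP_{m-1}$ over $U$, then $M$ is of type $FP_m$, by the mapping cone construction. By induction, every finitely generated $A$-module is of type $FP_m$ over $U$ for every $m$. This is equivalent to (H2) [Br, §VIII.4]. ∎

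## 7. Further consequences

### Characteristic zero

Suppose that $k$ has characteristic zero and $U(L)$ is noetherian. By Theorem C, the adjoint module $U(L)\cong\bigoplus_nS^nL$ is a direct sum of noetherian modules. In particular, every $H_q(L,S^nL)$ is finite-dimensional. So is the space of invariant polynomials on $L$ of each fixed degree.

Theorem A also shows that a counterexample in characteristic zero cannot come from a noetherian integral form.

**Corollary 7.1.** *Let $R$ be a commutative ring in which some prime number is not invertible, for example a finitely generated subring of $\mathbb C$. Let $L$ be a Lie algebra over $R$ that is free as an $R$-module. If $U_R(L)$ is left noetherian, then $L$ has finite rank.*

*Proof.* Choose a maximal ideal $\mathfrak m$ of $R$ containing a prime number. The algebra $U_{R/\mathfrak m}(L/\mathfrak mL)$ is a quotient of $U_R(L)$, so it is noetherian. By Theorem A, $L/\mathfrak mL$ is finite-dimensional. Its dimension is the rank of $L$. ∎

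### Pro-$p$ groups

Let $G$ be a finitely generated pro-$p$ group with Zassenhaus filtration $(G_n)$, and put $\mathfrak g=\bigoplus_{n\geq1} G_n/G_{n+1}$. Filter $\mathbb F_p[[G]]$ by the powers of its augmentation ideal. We use two classical results, for which see [DDMS, Chapters 11–12].

- (Jennings, Lazard, Quillen.) The restricted Lie algebra $\mathfrak g$ is generated by $\mathfrak g_1$, and $\operatorname{gr}\mathbb F_p[[G]]\cong u(\mathfrak g)$.
- (Lazard.) The group $G$ is $p$-adic analytic if and only if $\mathfrak g_n=0$ for some $n$.

The "if" direction of the next corollary is classical. The converse follows from §6.

**Corollary 7.2.** *The algebra $\operatorname{gr}\mathbb F_p[[G]]$ is noetherian if and only if $G$ is $p$-adic analytic.*

*Proof.* Let $L$ be the ordinary Lie subalgebra generated by the finite-dimensional space $\mathfrak g_1$. Then $\mathfrak g$ is spanned by a homogeneous basis of $L$ together with the iterated $p$-th powers of its elements.

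If $u(\mathfrak g)$ is noetherian, the proof of Theorem B shows that $\dim L<\infty$. Hence $\mathfrak g_n=0$ for all large $n$ prime to $p$, and $G$ is analytic.

Conversely, suppose $\mathfrak g_n=0$. Since $L$ is generated in degree one, it vanishes in all degrees at least $n$. So $\dim L<\infty$, and $u(\mathfrak g)$ is noetherian by Theorem B. ∎
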